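\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}

\newcommand{\C}{{\mathbb C}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\bz}{{\mathbf z}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\sing}{\operatorname{Sing}}
\newcommand{\farc}{\widehat{\operatorname{Arc}}}

\begin{document}

\title{Arc spaces of compound Du Val singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

For a point $p$ of a complex variety or analytic space $X$, let $\farc(p\in X)$ denote the scheme of formal arcs $\spec\C[[t]]\to X$ that start at $p$. Nash \cite{nash} asked for a description of its irreducible components. The generic arc of a component defines the valuation of a divisor over $X$, and this assignment is the {\it Nash map}. For a normal surface singularity its image consists of the exceptional curves of the minimal resolution \cite{FP}. For an isolated singularity of any dimension the image contains the exceptional divisors of a minimal model \cite{dFD}, but this says nothing about terminal singularities.

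The first class to understand is therefore that of $cDV$ singularities, the hypersurface singularities whose general surface section is Du~Val. Johnson and Koll\'ar \cite[Thm.1]{JK} settled type $cA$: the arc space of $\bigl(xy=f(\bz)\bigr)$ has $\mult_0f-1$ components. Three-dimensional quotients of these are studied in \cite{chen, lin}. Much less is known for types $cD$ and $cE$. For isolated $cDV$ points, de~Fernex and Wang \cite{dFW} matched the components with those of the jet schemes of high order. Using this, Fu, Li and Zuo \cite{FLZ} counted them for the 3-folds $x^2+y^3=z^N+w^M$ with $N=3,4,5$.

In this paper we find the components for all $cDV$ singularities, isolated or not, in every dimension. Such a singularity can be written as
$$
X=\bigl(x^2=y^3+a(\bz)y+b(\bz)\bigr)\subset\C^{n+2},\qquad \bz=(z_1,\dots,z_n),
\eqno{(*)}
$$
where $a,b$ are holomorphic, $\Delta:=4a^3+27b^2\not\equiv0$, and $\mult_0a\le3$ or $\mult_0b\le5$; see (\ref{weier}). Here $p$ is the singular point of the cubic over $\bz=0$. We view $(*)$ as an elliptic curve over the field of meromorphic germs at $0\in\C^n$.

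Let $D_1\cong\bP^{n-1}$ be the divisor obtained by blowing up $0\in\C^n$. Blowing up the generic point of a prime divisor of $D_1$ gives a divisor $D_2$, which is a projective line over the residue field of the center. Next we blow up a closed point of this line that is not on the birational transform of $D_1$ to get $D_3$, and so on. We say that $D_k$ has {\it level} $k$, and call it {\it admissible} if
$$
\ord_{D_k}a\ge4(k-1)\quad\mbox{and}\quad\ord_{D_k}b\ge6(k-1).
$$
The admissible divisors form a finite tree with root $D_1$ and at most 6 levels. Let $\cN_D$ be the N\'eron model of $(*)$ over the valuation ring of $D$, and $c(D)$ the number of irreducible components of its closed fiber. The values of $c(D)$ are listed in (\ref{tate}). The main result is proved in Section \ref{sec.cdv}.

\begin{thm}\label{main.thm}
Let $(p\in X)$ be a $cDV$ singularity of dimension $\ge3$, written as in $(*)$.
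\begin{enumerate}
\item The irreducible components of $\farc(p\in X)$ correspond bijectively to the pairs $(D,C)$, where $D$ is admissible and $C$ is an irreducible component of the closed fiber of $\cN_D$, the identity component being omitted for $D=D_1$. Their number is thus
$$
N(X)=-1+\sum_{D\ {\rm admissible}}c(D).
$$
\item A general arc in the component of $(D,C)$ lifts to an arc that meets $C$ transversally. The divisors $C$ in {\rm (1)} are exactly the divisors with center $p$ and discrepancy $\dim X-2$.
\end{enumerate}
\end{thm}

A $cA$-type singularity can be written as $x^2=y^3+y^2+f(\bz)$. Then $D_1$ is the only admissible divisor and its fiber is a split $I_m$, where $m=\mult_0f$. So \cite[Thm.1]{JK} is the case of multiplicative reduction.

\begin{exmp}
Let $X=\bigl(x^2=y^3+b(\bz)\bigr)$ with $\mult_0b=5$. If the leading form of $b$ is square free, then $N(X)$ is the number of its irreducible factors.

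If $b=z^5+u^M$ with $M\ge6$, the admissible divisors are the monomial valuations with weights $(k,1)$ such that $e_k:=\min\{5k,M\}-6(k-1)\ge0$. For $e_k=0,\dots,5$ they contribute $1,1,3,4,3,1$ if $M<5k$ and $1,1,2,2,2,1$ otherwise. This reproduces the table of \cite{FLZ} for $N=5$.
\end{exmp}

Section \ref{sec.count} gives closed formulas for type $cD$, and it shows exactly when the count of \cite{JK} persists in the other types. Let $\fm$ be the ideal of $0\in\C^n$.

\begin{thm}\label{bound.thm}
Let $X$ be as in Theorem \ref{main.thm}, of type $cA_r$, $cD_r$ or $cE_r$. Set $\ell=1,2,3,4,6$ for the types $A,D,E_6,E_7,E_8$. Then $N(X)\le r$, and equality holds iff there is a $z\in\fm\setminus\fm^2$ such that
$$
\Delta\in\bigl((z)+\fm^\ell\bigr)^{\mult_0\Delta}.
$$
\end{thm}

In \cite[Question 4]{JK} it is asked whether a general arc on a $cDV$ singularity lies on a Du~Val surface section. We answer this in Section \ref{sec.side}.

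\begin{thm}\label{section.thm}
Let $\phi$ be a general arc in the component of $(D,C)$. There is a smooth formal 3-fold $L\subset\C^{n+2}$ containing $\phi$ such that $X\cap L$ is Du~Val iff $D=D_1$.
\end{thm}

So the answer is positive exactly when there is no admissible divisor of level 2. It is negative for $x^2=y^3+z^3+u^6$, and in type $cE_8$ it is negative for every component. One purpose of the question was to obtain sideways deformations. These exist nonetheless.

\begin{thm}\label{side.thm}
Let $(p\in X)$ be a $cDV$ singularity with $\dim\sing X\le\dim X-3$. Every arc through $p$ that is not contained in $\sing X$ extends to a morphism $\Phi:\spec\C[[t,s]]\to X$ such that $\Phi^{-1}(\sing X)$ is the closed point. In particular, $X$ is arc-wise Nash-trivial in the sense of \cite[Sec.5]{JK}.
\end{thm}

Theorem \ref{main.thm} rests on the following result, proved in Section \ref{sec.mld}. For isolated $cDV$ points it is essentially contained in \cite{dFW}.

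\begin{thm}\label{mld.thm}
Let $(p\in X)$ be a canonical hypersurface singularity such that every divisor with center $p$ has discrepancy $\ge\dim X-3$. Then the Nash map is a bijection from the irreducible components of $\farc(p\in X)$ onto the divisors of minimal discrepancy with center $p$. The minimum is $\dim X-2$ if $X$ is $cDV$ and $\dim X-3$ otherwise.
\end{thm}

This applies, for instance, to all terminal 4-fold hypersurface singularities. The bound $\dim X-3$ cannot be lowered; see Example \ref{sharp.exmp}. In Section \ref{sec.subsets} we replace $p$ by an arbitrary closed subset and prove the $cDV$ case of the conjecture in \cite[Sec.5]{JK}. We do not determine the essential divisors.

\section{Arcs on $cDV$ singularities}\label{sec.cdv}

We write $A(E)$ for the log discrepancy of a divisor $E$, that is, its discrepancy plus 1, and set $A(q\cdot\ord_E)=qA(E)$. We use inversion of adjunction in the following form \cite[5.50]{KM}. If $S$ is a log terminal hypersurface in a manifold $M$, and $B$ is an effective ${\mathbb Q}$-divisor not containing $S$, then $(M,S+B)$ is log canonical near $S$ iff $(S,B|_S)$ is log canonical. This holds both algebraically and for analytic germs.

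\begin{say}[Weierstrass equations]\label{weier}
A normal hypersurface double point has an equation $x^2=g$. If $\mult_0g=3$, then Weierstrass preparation brings it to the form $x^2=y^3+ay+b$. If $\mult_0g=2$, we can write it as $x^2=y^3+y^2+f(\bz)$ and complete the cube. In both cases $\Delta\not\equiv0$ by normality.

If $\mult_0g\ge4$, the general surface section has order $\ge4$ for the weights $(2,1,1)$. If $\mult_0a\ge4$ and $\mult_0b\ge6$, it has order $\ge6$ for the weights $(3,2,1)$. Such surfaces are not Du~Val. In the remaining case
$$
\mu:=\min\{3\mult_0a,\ 2\mult_0b\}\le10.
$$
Let $(z,\bu)=(z,u_1,\dots,u_{n-1})$ be general linear coordinates on $\C^n$. Then $S:=X\cap(\bu=0)$ is a minimal Weierstrass fibration over a disc, so it is Du~Val at $p$. Thus the singular points of the equations $(*)$ are exactly the $cDV$ singularities. Recall that these are canonical.

If $X$ is not of type $cA$, then $p=0$, and the types $cD_r,cE_6,cE_7,cE_8$ correspond to the Kodaira fibers $I^*_{r-4},IV^*,III^*,II^*$ along $D_1$; compare the normal forms in \cite{mar}. In these cases $\mult_0\Delta=r+2$, and $\mu=6,8,9,10$ respectively.
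\end{say}

\begin{lem}\label{adj.lem}
For $0<\epsilon\ll1$ the pair $\bigl(\C^{n+2},\,X+\sum_i(u_i=0)+\epsilon(x=0)\bigr)$ is log canonical at $p$. Every divisor $E$ over $X$ with center $p$ satisfies
$$
A(E)\ge1+\textstyle\sum_i\ord_Eu_i\ge n.
$$
\end{lem}

Proof. The pair $\bigl(S,\epsilon(x=0)\bigr)$ is log canonical. Apply inversion of adjunction first to $S\subset\C^3$ and then once for each $u_i$. Restricting the resulting pair to $X$ gives $A(E)>\sum_i\ord_Eu_i$, and both sides are integers. \qed

\begin{say}[The admissible divisors]\label{tree}
For a divisor $D$ over $0\in\C^n$, let $j(D)$ be the largest $j$ such that $\ord_Da\ge4j$ and $\ord_Db\ge6j$. Thus $j(D)=\lfloor\frac1{12}\ord_DI\rfloor$, where $I=(a^3,b^2)$.

By Zariski's lemma \cite[2.45]{KM}, repeatedly blowing up the generic point of the center of $D$ gives a finite sequence $D_1,\dots,D_k=D$. Let $Z_i\subset D_i$ be the center that produces $D_{i+1}$. Assume that $\ord_D\fm=1$. Then no $Z_i$ lies on an earlier exceptional divisor, so
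$$
A(D_{i+1})=A(D_i)+\codim Z_i-1,\qquad \ord_{D_{i+1}}I=\ord_{D_i}I+\mu_i,
$$
where $\mu_i$ is the order of the weak transform of $I$ at $Z_i$. These orders do not increase, so $\mu_i\le\mu<12$. Hence $A(D)\ge n+k-1$ and $j(D)\le k-1$. Equality holds in both iff every $Z_i$ has codimension 2 and $\ord_DI\ge12(k-1)$. Therefore
$$
D\mbox{ is admissible}\quad\Longleftrightarrow\quad\ord_D\fm=1\ \mbox{ and }\ A(D)-j(D)=n.
\eqno{(\ref{tree}.1)}
$$
Suppose that $D_{k+1}$ is admissible. Then $12(k-1)<\ord_{D_k}I<12k$. So $D_k$ is admissible, with additive reduction, and $Z_k$ is one of the finitely many prime divisors of $D_k$ on which the weak transform of $I$ vanishes. We call $D_{k+1}$ a {\it child} of $D_k$. Finally, $12(k-1)\le k\mu$ bounds the level by $12/(12-\mu)\le6$.
\end{say}

\begin{say}[Proof of Theorem \ref{main.thm}]
By Theorem \ref{mld.thm} and Lemma \ref{adj.lem}, we need to list the divisors $E$ with center $p$ and $A(E)=n$. They depend only on the completed local ring, so we may view them as valuations of the function field of the elliptic curve $(*)$.

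Let $D$ be any divisor over $0\in\C^n$, with local equation $\pi$, and set $j=j(D)$. The minimal Weierstrass model along $D$ has coordinates $x'=x/\pi^{3j}$ and $y'=y/\pi^{2j}$. The relative differentials of $\cN_D$ are generated by $dy'/x'=\pi^jdy/x$. Thus the generator $\frac{dy}x\wedge dz_1\wedge\dots\wedge dz_n$ of $K_X$ is $\pi^{A(D)-j-1}$ times a generator of $K_{\cN_D}$. If a divisor $E$ has its center in the closed fiber of $\cN_D$ and $\ord_E\pi=1$, we get that
$$
A(E)=A(D)-j(D)+\bigl(\mbox{discrepancy of $E$ over $\cN_D$}\bigr).
\eqno{(\thethm.1)}
$$
Since $\cN_D$ is regular, the last term is $\ge0$, and it is $0$ iff $E$ is a component $C$ of the closed fiber.

Next we find the center of $C$ on $X$. The identity component is the smooth locus of the closed fiber of the minimal Weierstrass model, and the other components are contracted to its singular point. If $j\ge1$, then $x=\pi^{3j}x'$ and $y=\pi^{2j}y'$ vanish along every $C$, so the center is $p=0$. If $j=0$, the closed fiber is the constant cubic over $\bz=0$, so the center is $p$ iff $C$ is not the identity component. It follows that $A(D)-j(D)\ge n$ for every $D$. Indeed, this is clear if $j=0$, and otherwise we apply Lemma \ref{adj.lem} to $C$.

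By (\ref{tree}.1), every pair $(D,C)$ listed in the theorem gives a divisor with center $p$ and $A(C)=n$. Different pairs give different valuations.

Conversely, let $E$ have center $p$ and $A(E)=n$. Since $n\ge2$, Lemma \ref{adj.lem} gives $\ord_Eu_1=1$. The restriction of a divisorial valuation to the base is divisorial if it is nontrivial. So $\ord_E$ restricts to $\ord_D$ for some $D$ over $0\in\C^n$, and $\ord_D\fm=1$. Thus $E$ is a component of multiplicity 1 in the closed fiber of a normal model over the valuation ring of $D$. In characteristic 0 such a model is smooth over the base at the generic point of $E$. By the N\'eron mapping property \cite[Sec.1.2]{BLR}, $E$ has a center on $\cN_D$. Now (\thethm.1) shows that $A(D)-j(D)=n$ and that $E$ is a component of the closed fiber. By (\ref{tree}.1), $D$ is admissible.

The assertion about general arcs is the description of the component of $E$ given in (\ref{setup}) and Proposition \ref{rigid.prop}. \qed
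\end{say}

\begin{say}[The numbers $c(D)$]\label{tate}
The components of the closed fiber are the Galois orbits on the group of geometric components. They are computed by Tate's algorithm; see \cite{tate} or \cite[IV.9]{sil}. Set $\alpha=a/\pi^{4j}$, $\beta=b/\pi^{6j}$ and $\delta=\delta(D)=\ord_D\Delta-12j$. Let $\bar f\in\C(D)$ denote the residue of $f/\pi^{\ord_Df}$. The fiber is $I_\delta$ if $\alpha$ or $\beta$ is a unit. Otherwise it is $I^*_{\delta-6}$ if $3\ord_D\alpha<\delta$, and it is determined by $\delta$ if $3\ord_D\alpha\ge\delta$.
$$
\begin{array}{l|l|l}
\mbox{fiber}&\delta&c(D)\\ \hline
I_0,\ II,\ II^*&0,\ 2,\ 10&1\\
III,\ III^*&3,\ 9&2\\
IV,\ IV^*&4,\ 8&3\mbox{ if $\bar b$ is a square, }2\mbox{ if not}\\
I_\delta&\ge1&\delta\mbox{ if $\bar b$ is a square, }\lfloor\delta/2\rfloor+1\mbox{ if not}\\
I_0^*&6&1+\mbox{number of irreducible factors of }Q\\
I^*_{\delta-6}&\ge7&4\mbox{ if $\bar b^{\delta}\bar\Delta$ is a square, }3\mbox{ if not}
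\end{array}
$$
Here $Q\in\C(D)[T]$ is the reduction of $T^3+(\alpha/\pi^2)T+\beta/\pi^3$.
\end{say}

\section{Arcs and minimal discrepancies}\label{sec.mld}

The proof of Theorem \ref{mld.thm} has two halves. One is a dimension count on jet schemes, in the manner of \cite{EMY, dFW}. The other combines Reguera's curve selection lemma \cite{reg} with the idea of \cite{dFD} to compare canonical forms along a family of arcs. Our germs need not be algebraic, so we include a proof of curve selection.

\begin{say}[Set-up]\label{setup}
Let $X=(F=0)$ be a canonical hypersurface of dimension $d$ in a manifold $M$, and let $\emptyset\ne Z\subsetneq X$ be closed. We allow two cases.
\begin{enumerate}
\item $M$ is the germ $(0\in\C^{d+1})$, $Z=\{0\}$ and $F(x_0,0,\dots,0)\not\equiv0$.
\item $M$ is a smooth affine variety with \'etale coordinates $x_0,\dots,x_d$, and $X$ is irreducible.
\end{enumerate}
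We may assume that $G:=\partial F/\partial x_0$ is not identically zero on $X$. Then $\omega=dx_1\wedge\dots\wedge dx_d/G$ generates $K_X$. Let $\cA=\farc(Z\subset X)$ be the scheme of arcs on $X$ that start in $Z$, and $J_m$ the corresponding scheme of $m$-jets. Let $\lambda\ge1$ be the minimum of $A(E)$ over the divisors whose center is contained in $Z$.

Realize such an $E$ as a smooth divisor on a projective resolution $Y\to X$. The arcs on $Y$ that start in $E$ form an irreducible set. Let $\phi_E\in\cA$ be the image of its generic point. Any arc whose valuation is a multiple of $\ord_E$ lifts to this set, so it is a specialization of $\phi_E$.

We use the following fact from \cite[Sec.2]{ELM}; see also \cite{dFEI}. Take an irreducible cylinder in the arc space of a smooth variety, and assume that it does not dominate the variety. Then its generic arc defines a divisorial valuation $w$, and
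$$
\mbox{the codimension of the cylinder is at least }A(w).
\eqno{(\ref{setup}.3)}
$$
Here is a consequence. Assume that $\bigl(M,X+\sum c_i(f_i=0)\bigr)$ is log canonical, $c_i\ge0$ and $e_i\le m+1$. Applying (\ref{setup}.3) to the arcs of $M$ that start in $Z$ and satisfy $\ord F\ge m+1$ and $\ord f_i\ge e_i$, we get
$$
\dim\{\gamma\in J_m:\ord_\gamma f_i\ge e_i\ \forall i\}\le d(m+1)-\textstyle\sum c_ie_i.
\eqno{(\ref{setup}.4)}
$$
\end{say}

\begin{say}[Stratification by the order of $G$]\label{strata}
Let $\cA^e\subset\cA$ and $J_m^e\subset J_m$ be the subschemes where the coefficients of $t^0,\dots,t^{e-1}$ in $G$ vanish and that of $t^e$ is invertible. Write $x_0(t)=x_0^*+t^{e+1}h$ with $\deg x_0^*\le e$, and set $x'=(x_1,\dots,x_d)$. Taylor's formula gives
$$
F(x_0,x')=F(x_0^*,x')+t^{2e+1}\bigl(h\cdot(\mbox{unit})+th^2(\cdots)\bigr).
$$
So $F=0$ requires that $F(x_0^*,x')\equiv0\bmod t^{2e+1}$, and then it determines $h$ uniquely. Let $\Sigma_e$ be the scheme of finite type that parametrizes the pairs $(x_0^*,\ x'\bmod t^{2e+1})$ satisfying these conditions, together with the starting point in $Z$. For $m\ge2e$ we obtain
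$$
\cA^e\cong\Sigma_e\times\bA^\infty,\qquad J_m^e\cong\Sigma_e\times\bA^{d(m-2e)}\times\bA^e,
\eqno{(\ref{strata}.1)}
$$
where $\bA^e$ records the last $e$ coefficients of $x_0$.

For an irreducible component $V\subset\Sigma_e$, let $\cA(V)$ and $J_m(V)$ be its preimages. Every jet in $J_m(V)$ agrees up to order $m-e$ with an arc in $\cA(V)$. Also
$$
\dim J_m(V)=d(m+1)-\gamma(V),\quad\mbox{where}\quad\gamma(V):=d(2e+1)-\dim V-e.
$$
An arc $x'(t)$ has only finitely many lifts to $\cA^e$. So the image of $\cA(V)$ in the arc space of $\C^d$ is an irreducible cylinder of codimension $\gamma(V)+e$. Its valuation $w$ is divisorial, hence so is the valuation $v$ of the generic arc of $\cA(V)$, which extends $w$. The ramification formula \cite[5.20]{KM} and (\ref{setup}.3) give
$$
A(v)=A(w)-v(G)\le\gamma(V).
\eqno{(\ref{strata}.2)}
$$
\end{say}

\begin{prop}\label{cover.prop}
Let $\lambda_0\le\lambda$. Assume that for every $m\gg1$ there is a closed subset $P_m\subset J_m$ that contains the image of $\cA$ and whose irreducible components all have dimension $\ge d(m+1)-\lambda_0$. Then $\lambda=\lambda_0$, and $\cA$ is the union of the closures of finitely many $\phi_E$ with $A(E)=\lambda$.
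\end{prop}

Proof. By inversion of adjunction, $\bigl(M,X+\epsilon(G=0)\bigr)$ is log canonical near $X$ for some $\epsilon>0$. Fix $e_0>\lambda_0/\epsilon$ and take $m\gg e_0$. By (\ref{setup}.4), $G$ has order $<e_0$ at the generic point of each component of $P_m$. So $P_m$ is covered by the closures of those $J_m(V)$ for which $e<e_0$ and $\gamma(V)\le\lambda_0$. These $V$ form a finite, nonempty set that does not depend on $m$.

Take a function on $\cA$ that vanishes on the corresponding $\cA(V)$. For large $m$ it comes from $J_{m-e_0}$. Then it vanishes on the $J_m(V)$, hence on $P_m$, hence at every point of $\cA$. So the union of these $\cA(V)$ is dense. By (\ref{strata}.2), the valuation $q\cdot\ord_E$ of each of them satisfies $q\lambda\le qA(E)\le\lambda_0$. Thus $q=1$ and $A(E)=\lambda=\lambda_0$, and $\cA(V)$ lies in the closure of $\phi_E$. \qed

\begin{prop}\label{rigid.prop}
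If the center of $E$ is contained in $Z$ and $A(E)=\lambda$, then $\phi_E$ is the generic point of an irreducible component of $\cA$.
\end{prop}

Proof. Let $(R,\fm_R)$ be the local ring of $\cA$ at $\phi_E$. We first check that $\fm_R$ is finitely generated. Choose an open set $U=\spec\cO_X[f_1/f_0,\dots,f_k/f_0]\subset Y$ such that $E\cap U=(f_1/f_0=0)$ is not empty. The conditions
$$
\ord f_0=\ord_Ef_0,\qquad\ord f_i\ge\ord f_0,\qquad\ord f_1>\ord f_0
$$
hold for $\phi_E$, and they force an arc to lift to $U$ and to start in $E$. So they define a locally closed subset of $\cA^e$ with generic point $\phi_E$, where $e=\ord_EG$. Only finitely many coefficients are involved, so by (\ref{strata}.1) the ideal of $\phi_E$ in $\cA^e$ is finitely generated. Finally, $\cA^e\subset\cA$ is locally defined by $e$ equations.

Assume that $\dim R>0$. By Nakayama's lemma $\fm_R^i\ne\fm_R^{i+1}$ for every $i$. So the completion of $R$ is noetherian and has positive dimension. Normalizing a curve in it gives a local $\C$-algebra map $R\to K[[s]]$ that does not kill $\fm_R$, where $K$ is a field. Equivalently, we have a homomorphism
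$$
\Phi^*:\cO_X\to B:=K[[s,t]]
$$
that maps the ideal of $Z$ into $(t)$. For $s=0$ it gives $\phi_E$, so it is injective. Over $K((s))$ it gives an arc $\phi'\ne\phi_E$ that specializes to $\phi_E$. We show that the valuation of $\phi'$ is $\ord_E$. Then $\phi'$ is also a specialization of $\phi_E$, which is impossible.

Take coordinates $y_1,\dots,y_d$ at the generic point of $E=(y_1=0)$. Along $\phi_E$ we have $y_1=\xi_1t+\cdots$ and $y_i=\xi_i+\cdots$ for $i>1$, where the $\xi_i\in K$ are algebraically independent over $\C$. Choose $\C$-derivations $\theta_1,\dots,\theta_d$ of $K$ dual to the $\xi_i$, and let them act on $B$ coefficientwise. Set $\theta_0=\partial/\partial s$. Let $\omega_i$ be the value of $\Phi^*\omega$ on $\theta_0,\dots,\theta_d$ with $\theta_i$ left out, that is,
$$
\omega_i=\det\bigl(\theta_k\Phi^*x_l\bigr)_{k\ne i,\ l\ge1}\big/\Phi^*G.
$$

We claim that $\omega_i\in t^\lambda B$. We may assume that the preimage of $Z$ in $Y$ is a divisor, and that its union with the exceptional set has simple normal crossings. For a height 1 prime ${\mathfrak p}\subset B$, lift $\spec B_{\mathfrak p}$ to $Y$. Near the image of the closed point there are coordinates adapted to the divisors such that
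$$
\omega=(\mbox{unit})\cdot\textstyle\prod_l \eta_l^{k_l}\,d\eta_1\wedge\dots\wedge d\eta_d.
$$
Here $k_l\ge0$ since $X$ is canonical, so $\omega_i\in B_{\mathfrak p}$. If ${\mathfrak p}=(t)$, the closed point maps into a divisor over $Z$, say $(\eta_1=0)$. Then $t$ divides $\Phi^*\eta_1$ and every $\theta_k\Phi^*\eta_1$, and $k_1+1\ge\lambda$. This proves the claim.

In the coordinates $y_i$ we see that $\omega_0|_{s=0}$ has order exactly $A(E)=\lambda$ in $t$. So $\omega_0/t^\lambda$ is a unit, and
$$
\theta:=\theta_0+\textstyle\sum_{i\ge1}(-1)^i(\omega_i/\omega_0)\,\theta_i
$$
is a derivation of $B$ with $\theta t=0$ and $\theta s=1$. By Cramer's rule it kills $\Phi^*x_1,\dots,\Phi^*x_d$. Since $\Phi^*G\ne0$, it kills all of $\Phi^*\cO_X$.

For $0\ne f\in\cO_X$ write $\Phi^*f=t^kg$ with $g(s,0)\ne0$. Then $\theta g=0$. If $g(s,0)$ had order $l\ge1$ in $s$, then $(\theta g)(s,0)$ would have order $l-1$. Hence $g$ is a unit, and $f$ has order $k$ along both $\phi'$ and $\phi_E$. \qed

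\begin{say}[Proof of Theorem \ref{mld.thm}]
The assumption says that $\lambda\ge d-2$. By (\ref{weier}) we are in one of the following cases, with coordinates centered at $p$. In each of them $F$ has order $\ge\rho$ for the given weights $w_i$.
$$
\begin{array}{l|l|c|c}
\mbox{singularity}&\mbox{weights}&\rho&\lambda_0:=\sum w_i-\rho\\ \hline
cDV&(1,\dots,1)&2&d-1\\
\mult_0F\ge3&(1,\dots,1)&3&d-2\\
x^2=g,\ \mult_0g\ge4&(2,1,\dots,1)&4&d-2\\
\mult_0a\ge4,\ \mult_0b\ge6&(3,2,1,\dots,1)&6&d-2
\end{array}
$$
Thus $\lambda_0\le\lambda$; in the first row this is Lemma \ref{adj.lem}. Every arc through $p$ satisfies $\ord x_i\ge w_i$. This is clear except in the last row. There $\ord y=1$ would give $\ord x^2=3$, so $\ord y\ge2$ and $\ord x\ge3$.

Let $P_m\subset J_m$ be defined by the conditions $\ord x_i\ge w_i$. It is cut out by $m+1-\rho$ equations in an affine space of dimension $(d+1)(m+1)-\sum w_i$. So its components have dimension $\ge d(m+1)-\lambda_0$, and Propositions \ref{cover.prop} and \ref{rigid.prop} apply. \qed
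\end{say}

\begin{exmp}\label{sharp.exmp}
The normal toric hypersurface $X=(x_1\cdots x_5=y_1y_2^2)\subset\C^7$ is canonical. A toric valuation $v$ has $A(v)=v(y_1)+v(y_2)$. If its center is the origin, then $v(y_1)+2v(y_2)\ge5$. So the minimal discrepancy at the origin is $2=\dim X-4$.

The conditions $\ord y_1\le3$ and $\ord y_2\le1$ are open in $\farc(0\in X)$, and they force the orders to be $(1,1,1,1,1,3,1)$. They define an irreducible set, since $y_1$ is determined by the other coordinates. Its closure is a component whose divisor has discrepancy 3.
\end{exmp}

\section{The number of components}\label{sec.count}

Let $f_i$ denote the homogeneous part of degree $i$ of a function $f(\bz)$. The divisors of level 2 correspond to the irreducible forms $H$, and
$$
\ord_Df=\min_i\,\{i+\ord_Hf_i\}.
\eqno{(**)}
$$
So $D$ is admissible iff $H^{4-i}\mid a_i$ for $i<4$ and $H^{6-i}\mid b_i$ for $i<6$. Given coordinates $(z,\bu)$, let $w_k$ be the monomial valuation with weights $(k,1,\dots,1)$. For integral $k$ it is a divisor of level $k$. The condition in Theorem \ref{bound.thm} says that $w_\ell(\Delta)=\ell\mult_0\Delta$.

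\begin{prop}\label{cD.prop}
Let $X$ be of type $cD_r$.
\begin{enumerate}
\item Let $r=4$. If $w_2(a)\ge4$ and $w_2(b)\ge6$ in some linear coordinates, then $N(X)=4$. Otherwise $N(X)$ is the number of irreducible factors of $y^3+a_2y+b_3$.
\item Let $r\ge5$. Choose linear coordinates such that $a_2=-3z^2$ and $b_3=2z^3$. Set $\sigma=1$ if $z^r\Delta_{r+2}$ is a square and $\sigma=0$ if not. Then
$$
N(X)=2+\sigma+\max\bigl\{0,\ \lfloor\tfrac12w_2(\Delta)\rfloor-5\bigr\}.
$$
\end{enumerate}
\end{prop}

Proof. By (\ref{tate}), $c(D_1)-1$ is the number of factors in (1) and $2+\sigma$ in (2). Since $\mu=6$, any other admissible divisor has level 2. Then $H^2\mid a_2$ and $H^3\mid b_3$, so $H=z$ is linear and unique, and the divisor is $w_2$. If $r=4$ and $w_2$ is admissible, then the cubic has three factors and $\Delta_6$ is a nonzero multiple of $z^6$. So the fiber along $w_2$ is $I_0$, which proves (1).

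In case (2) we have $w_2(a^3)\in\{9,12\}$ and $w_2(b^2)\in\{8,10,12\}$. Hence $w_2$ is admissible iff $w_2(\Delta)\ge12$, and then the fiber is $I_\delta$ with $\delta=w_2(\Delta)-12$. If $\delta>0$, the weighted leading form of $b$ is a cube, so it is $2\bigl(z+q(\bu)\bigr)^3$ for a quadratic form $q$. This is not a square. Thus $c=\lfloor\delta/2\rfloor+1$ in all cases. \qed

\begin{say}[Proof of Theorem \ref{bound.thm} for types $cA$ and $cD$]
In type $cA_r$ we have $N(X)=r$, and the condition on $\Delta$ is empty. In type $cD_4$ use Proposition \ref{cD.prop} and Lemma \ref{iso.lem} below.

For $cD_r$ with $r\ge5$ we have $w_2(\Delta)\le2r+4$. If equality holds, then $\Delta_{r+2}$ is a multiple of $z^{r+2}$ and $\sigma=1$. So $N(X)\le r$, with equality iff the condition on $\Delta$ holds for the linear form $z$ of Proposition \ref{cD.prop}.

If the condition holds for some other function, then $\Delta_{r+2}$ is a multiple of a power of its linear part. It thus remains to check that $z\mid\Delta_{r+2}$. Writing $'$ for $\partial/\partial z$, we have
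$$
a\Delta'-3a'\Delta=27b\,(2ab'-3a'b).
$$
If $z\nmid\Delta_{r+2}$, then the leading form of the left side is $18z\Delta_{r+2}-3z^2\Delta'_{r+2}$. This is not divisible by $b_3=2z^3$, a contradiction. \qed
\end{say}

\begin{say}[Proof of Theorem \ref{bound.thm} for type $cE$]\label{cE.pf}
Here $\mult_0\Delta=\mu=r+2$ and $\ell=12/(12-\mu)$. We first bound $\sum c(D)$ for $n=2$. This part works for formal power series over any algebraically closed field of characteristic 0.

Choose coordinates $(z,u)$ such that $z^\mu$ occurs in $\Delta$. An admissible divisor $D$ of level $k$ is given by a substitution $z=\varphi(u)+u^k\zeta$, and the residues $\bar f_D$ are polynomials in $\zeta$. If $D'$ is the child centered at $\zeta=\zeta_0$, then
$$
\deg\bar f_{D'}\le\ord_{D'}f-\ord_Df\le\ord_{\zeta_0}\bar f_D,
\eqno{(\ref{cE.pf}.1)}
$$
and equality on the right implies equality on the left. Set $m(D_1)=\mu$ and $m(D')=\ord_{D'}\Delta-\ord_D\Delta$. Then
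$$
m(D')=12-\delta(D)+\delta(D'),\qquad\sum_{D'\ {\rm child\ of}\ D}m(D')\le m(D).
\eqno{(\ref{cE.pf}.2)}
$$

\medskip\noindent{\it Step 1: the trunk.} By (\ref{cE.pf}.2), the divisors with $m(D)=\mu$ form a chain $D_1,\dots,D_l$, which we call the trunk, and all other admissible divisors descend from $D_l$. We have $\delta(D_k)=\delta_k:=12-k(12-\mu)$, so $l\le\ell$. By Lemma \ref{iso.lem}, the fiber along $D_k$ is determined by $\delta_k$. The fibers and upper bounds for $c(D_k)$ are as follows.
$$
\begin{array}{c|l|l|l}
\mu&\delta_1,\dots,\delta_\ell&\mbox{fibers}&\mbox{bounds for }c(D_k)\\ \hline
8&8,4,0&IV^*,IV,I_0&3,3,1\\
9&9,6,3,0&III^*,I_0^*,III,I_0&2,3,2,1\\
10&10,8,6,4,2,0&II^*,IV^*,I_0^*,IV,II,I_0&1,2,2,2,1,1
\end{array}
$$
Indeed, for $\mu=9$ the cubic $Q$ has discriminant of degree 9 in $\zeta$, so it does not split completely. For $\mu=10$ we have $\deg\bar b=5$, so $\bar b$ is not a square. Moreover, for $k=3$ the coefficient of $T$ in $Q$ has degree $\le3$. Comparing degrees shows that $Q$ has no polynomial root, so it is irreducible.

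In each row the bounds add up to $r+1$. For $2\le k<\ell$, the bounds from the $k$th one onwards add up to $\delta_k$.

\medskip\noindent{\it Step 2: the branches.} Let $D$ be off the trunk, and let $c^+(D)$ be the sum of $c$ over $D$ and its descendants. We claim that
$$
c^+(D)\le\max\{1,\delta(D)\}.
\eqno{(\ref{cE.pf}.3)}
$$
If $D$ has no child, this follows from (\ref{tate}). Otherwise its fiber is additive, and we argue by descending induction on the level. Since $m(D)\le\mu-1\le9$, (\ref{cE.pf}.2) shows that $\delta:=\delta(D)\le7$, that $D$ has only one child $D'$, and that $\delta(D')\le\delta-3$. For $\delta=3,4$ we get $c^+(D)\le(\delta-1)+1$. No additive fiber has $\delta=5$.

If $\delta\ge6$, then $\mu=10$, $D$ is a child of $D_1$ and $m(D)=\delta+2$. For $\delta=6$ this gives $\delta(D')\le2$, so $c^+(D)\le4+2$. For $\delta=7$ the fiber is $I_1^*$. Then $\ord_Db=9$, and $\bar b_D$ is a cube of degree $\le9-5$, hence of degree $\le3$. Since $\ord_{D'}b\ge12$, (\ref{cE.pf}.1) gives $\ord_{D'}b=12$ and $\deg\bar b_{D'}=3$. So the fiber along $D'$ is $I_{\delta'}$ with $\delta'\le4$, and $\bar b_{D'}$ is not a square. Thus $D'$ has no child and $c^+(D)\le4+3$.

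\medskip\noindent{\it Step 3: the sum.} Assume that $D_l$ has $s\ge1$ children, with values $\delta'_1,\dots,\delta'_s$ of $\delta$. Set $\tau=12-\delta_l\ge2$, so that $\delta_{l+1}=\mu-\tau$. By (\ref{cE.pf}.2),
$$
\delta'_i<\delta_{l+1}\quad\mbox{and}\quad\textstyle\sum_i\delta'_i\le\delta_{l+1}-(s-1)\tau.
$$
In particular $l+1<\ell$ and $\delta_{l+1}\ge2$. We claim that $\sum_i\max\{1,\delta'_i\}<\delta_{l+1}$. This is clear for $s=1$. Let $s\ge2$. If some $\delta'_i>0$, the sum is at most $\sum_i\delta'_i+s-1<\delta_{l+1}$. Otherwise it is $s\le\mu/\tau<\mu-\tau$, since $2\le\tau\le\mu/2$.

By (\ref{cE.pf}.3), the branches contribute less than the unused bounds in the table. Therefore $\sum c(D)\le r+1$, and equality forces $l=\ell$.

\medskip\noindent{\it Step 4: arbitrary $n$.} Choose coordinates $(z,\bu)$ such that $\Delta$ is a unit times a Weierstrass polynomial of degree $\mu$ in $z$ without a $z^{\mu-1}$ term. Substituting $u_1=u$ and $u_i=\xi_iu$ for $i>1$, we view $a,b$ as elements of $\kappa[[z,u]]$, where $\kappa=\C(\xi_2,\dots,\xi_{n-1})$. The admissible centers on $D_1$ are components of $(\Delta_\mu=0)$, and these dominate $\bP^{n-2}_{\bu}$. So the substitution changes neither the tree nor the numbers $c(D)$. Passing to $\bar\kappa$ replaces each $D$ by one or more divisors and does not decrease $c$. Hence $N(X)\le r$.

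If equality holds, then $l=\ell$ over $\bar\kappa$. So all roots of the Weierstrass polynomial are congruent to one series $\varphi(u)$ modulo $u^\ell$. Their sum is 0, hence $\varphi\equiv0\bmod u^\ell$ and $w_\ell(\Delta)=\ell\mu$.

Conversely, assume that $w_\ell(\Delta)=\ell\mu$ in some coordinates. By Lemma \ref{iso.lem}, $w_k(a)\ge k\mu/3$ and $w_k(b)\ge k\mu/2$ for $k=\ell$, hence for all $k\le\ell$. So $w_1,\dots,w_\ell$ are admissible. For $k<\ell$, the only term that attains one of these bounds is $z^4$ in $b$, $z^3$ in $a$, or $z^5$ in $b$, according as $\mu=8,9$ or $10$. By (\ref{tate}) all bounds in the table are then attained, so $N(X)=r$. \qed
\end{say}

It remains to prove the lemma that recovers the orders of $a$ and $b$ from that of $\Delta$.

\begin{lem}\label{iso.lem}
Assume that $\mult_0\Delta=\mu$ and $w_k(\Delta)=k\mu$. Then $w_k(a)\ge k\mu/3$ and $w_k(b)\ge k\mu/2$.
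\end{lem}

Proof. Let $\nu\in[1,k]$ be the largest real number such that $w_\nu(a)\ge\nu\mu/3$ and $w_\nu(b)\ge\nu\mu/2$. Let $a^*,b^*$ be the parts of $a,b$ of exactly these weights. Assume that $\nu<k$. By maximality, $a^*$ or $b^*$ involves $\bu$. On the other hand, the $w_\nu$-leading form of $\Delta$ is $cz^\mu$ with $c\ne0$, so $4(a^*)^3+27(b^*)^2=cz^\mu$. Give $\bu$ a general value and set $z=t^6$. Then $(a^*/t^{2\mu},\,b^*/t^{3\mu})$ is a nonconstant map from a rational curve to the elliptic curve $4\alpha^3+27\beta^2=c$, which is impossible. \qed

\section{Du Val sections and sideways deformations}\label{sec.side}

\begin{say}[Proof of Theorem \ref{section.thm}]
Since $\ord_D\fm=1$, the projection of $\phi$ to $\C^n$ is a smooth formal curve $\Gamma$. If $D=D_1$, then the orders of $a,b,\Delta$ along $\Gamma$ equal their multiplicities. So $L=\C^2\times\Gamma$ cuts out a minimal Weierstrass fibration, which is Du~Val.

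Otherwise $p=0$, and the tangent direction $P$ of $\Gamma$ lies on the center $(H=0)$ of an admissible divisor of level 2. Choose formal coordinates such that $\Gamma$ is the $z_n$-axis, and give $\bz$ the weights $(2,\dots,2,1)$. The weighted order of a function $f$ is $\min_i\{i+\mult_Pf_i\}$. By $(**)$ it is $\ge4$ for $a$ and $\ge6$ for $b$. As in the proof of Theorem \ref{mld.thm}, it follows that $\phi$ is given by series $x(z_n)$ and $y(z_n)$ of orders $\ge3$ and $\ge2$.

Give $\tilde x=x-x(z_n)$ and $\tilde y=y-y(z_n)$ the weights 3 and 2. Then the equation $F$ of $X$ has weighted order $\ge6$ and quadratic part $\tilde x^2$. The ideal of the arc is ${\mathfrak a}=(\tilde x,\tilde y,z_1,\dots,z_{n-1})$.

Let $L$ be a smooth 3-fold containing the arc. If $\tilde x|_L$ has no linear term, then $\mult_0F|_L\ge3$. Otherwise $L$ has coordinates $\tilde x,\eta,z_n$ such that ${\mathfrak a}|_L=(\tilde x,\eta)$. For the weights $(3,2,1)$, every element of ${\mathfrak a}|_L$ has order $\ge2$, so $F|_L$ has order $\ge6$. In neither case is $X\cap L$ Du~Val. \qed
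\end{say}

In place of surface sections, we count parameters on a version of Drinfeld's finite dimensional model of the deformations of an arc \cite{dri}. Lemma \ref{adj.lem} and (\ref{setup}.4) show that, on a $cDV$ hypersurface of dimension $d$, the $m$-jets at a singular point form a set of dimension $\le dm+1$. At a smooth point the dimension is $dm$.

\begin{say}[Proof of Theorem \ref{side.thm}]
Write $X=(F=0)\subset\C^{d+1}$, and let $\phi$ be the arc. We may assume that $G=\partial F/\partial x_0$ has finite order $e\ge1$ along $\phi$. Write $\phi=P_0+t^{2e}\psi$, where $P_0$ is a vector of polynomials of degree $<2e$.

Consider the pairs $(q,P)$ near $(t^e,P_0)$, where $q(t)$ is monic of degree $e$ and $P(t)$ is a vector of $d+1$ polynomials of degree $<2e$. Let $W$ be the germ defined by
$$
q\mid G(P)\quad\mbox{and}\quad q^2\mid F(P).
$$
By Weierstrass division these are $3e$ holomorphic equations. So $\dim W\ge e+2e(d+1)-3e=2ed$.

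Let $W'\subset W$ be the closed analytic subset where $P$ maps some root of $q$ into $\sing X$. Suppose that $q$ has $k$ distinct roots, with multiplicities $e_i$. Then $P$ is determined by its $(2e_i-1)$-jets at the roots. These are jets on $X$ that start on the divisor $(G=0)$. All singular points near $p$ are $cDV$. So the $i$th jet depends on at most $2e_id-1$ parameters, and on at most $(d-3)+d(2e_i-1)+1=2e_id-2$ if it starts in $\sing X$. Adding $k$ parameters for the roots, we get $\dim W'\le2ed-1$.

Thus there is a curve $(q_s,P_s)$ in $W$ through $(t^e,P_0)$ that meets $W'$ only for $s=0$. Set $\Psi=P_s+q_s^2\psi$. In $\C[[t,s]]$ we have $F(\Psi)=q_s^2f$ and $G(\Psi)=q_sg$, where $f(t,0)=0$ and $g$ is a unit. Let $\Phi$ be obtained from $\Psi$ by adding $q_s\eta$ to the coordinate $x_0$. Then
$$
F(\Phi)=q_s^2\bigl(f+g\eta+\eta^2(\cdots)\bigr).
$$
By the implicit function theorem, $F(\Phi)=0$ for some $\eta(t,s)$ with $\eta(t,0)=0$. So $\Phi$ is a deformation of $\phi$ on $X$. Moreover, $G(\Phi)$ is a unit times $q_s$, and $\Phi\equiv P_s\bmod q_s$. Therefore
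$$
\Phi^{-1}(\sing X)=(q_s=0)\cap P_s^{-1}(\sing X)=\{(0,0)\}.\qed
$$
\end{say}

\section{Arcs through a closed subset}\label{sec.subsets}

The results of Section \ref{sec.mld} also describe the arcs that start in an arbitrary closed subset. The case $Z=\sing X$ is the one considered by Nash.

\begin{thm}\label{subset.thm}
Let $X$ be an algebraic variety whose singular points are all $cDV$, and let $Z\subsetneq X$ be closed. The irreducible components of $\farc(Z\subset X)$ correspond bijectively to the following divisors.
\begin{enumerate}
\item For each irreducible component of $Z$ that is not contained in $\sing X$, the divisor obtained by blowing up its generic point.
\item For each irreducible component $W$ of $Z\cap\sing X$ such that $Z$ has dimension $\le\dim W+1$ at the general point of $W$, the divisors $E$ with center $W$ and $A(E)=\codim W-1$.
\end{enumerate}
\end{thm}

Proof. Let $E$ be a divisor on a resolution, with center $W\subset X$. Blowing up a component of a general fiber of $E\to W$ gives a divisor over a point, with log discrepancy $A(E)+\dim W$. So Lemma \ref{adj.lem} gives
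$$
A(E)\ge\codim W-1,\quad\mbox{and}\quad A(E)\ge\codim W\ \mbox{ if }\ W\not\subset\sing X.
\eqno{(\ref{subset.thm}.3)}
$$
The second inequality is standard, and equality holds in it only for the blow-up of $W$.

The theorem is local on $X$, so we may assume that we are in case (\ref{setup}.2). Take a divisor listed in (1) or (2), and shrink $X$ around the generic point of its center. By (\ref{subset.thm}.3) it then has minimal log discrepancy among the divisors with center in $Z$. So it gives a component by Proposition \ref{rigid.prop}.

For the converse, first let $T\subsetneq X$ be irreducible and closed. The $m$-jets that start in $T$ are defined by $m$ equations in $T\times\bA^{(d+1)m}$, and the first of these is trivial if $T\subset\sing X$. Set $\lambda_T=\codim T-1$ if $T\subset\sing X$, and $\lambda_T=\codim T$ if not. By (\ref{subset.thm}.3) and Proposition \ref{cover.prop}, every component of $\farc(T\subset X)$ comes from a divisor with $A(E)=\lambda_T$.

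A component of $\farc(Z\subset X)$ is also a component of $\farc(T\subset X)$ for every irreducible $T\subset Z$ that contains its center. So it comes from a divisor $E$, and $A(E)=\lambda_T$ for all these $T$. If the center is not in $\sing X$, take $T$ to be a component of $Z$. Then (\ref{subset.thm}.3) shows that $E$ is listed in (1). Otherwise take $T$ to be a component $W$ of $Z\cap\sing X$. Then $A(E)=\codim W-1$, and the center is $W$ by (\ref{subset.thm}.3). Finally, every component $T$ of $Z$ that contains $W$ has $\codim T\ge\lambda_T=\codim W-1$. So $E$ is listed in (2). \qed

\medskip

For a 3-fold with isolated $cDV$ singularities, (2) consists of the components of $\farc(p\in X)$ for the singular points $p\in Z$ with $\dim_pZ\le1$. This is the description conjectured in \cite[Sec.5]{JK} for ${\mathbb Q}$-factorial, arc-wise Nash-trivial singularities. In the $cDV$ case the second hypothesis is automatic by Theorem \ref{side.thm}, and the first is not needed.

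\end{document}
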